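\documentclass[conference]{IEEEtran}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\add}{\mathrel{{+}{=}}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\head}[1]{\par\vspace{1ex}\noindent\textbf{#1}.\ }
\newcommand{\pf}{\par\vspace{1ex}\noindent\textit{Proof}:\ }
\newcommand{\done}{\hspace*{\fill}$\square$\par\vspace{1ex}}

\begin{document}

\title{Row Reduction of Sparse Matrices and In-Place \\ Encoding of Classical and Quantum LDPC Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the encoding of low-density parity-check (LDPC) codes by reversible circuits that have no workspace.

Every invertible $n \times n$ binary matrix with a bounded number of ones in each row and column is a product of $O(n^{3/2})$ elementary row additions. These may be arranged in $\sqrt{n}\,(\log n)^{O(1)}$ parallel steps. To our knowledge, the best previous bounds were those for arbitrary matrices, namely $O(n^2/\log n)$ and $O(n/\log n)$.

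It follows that every quantum LDPC code of length $n$ has a Clifford encoder with $O(n^{3/2})$ gates and depth $\sqrt{n}\,(\log n)^{O(1)}$ that acts only on the $n$ qubits of the code. Every classical LDPC code has an in-place systematic encoder with the same bounds.
\end{abstract}

\section{Introduction}

For arbitrary invertible binary matrices, the cost of row reduction is known up to constant factors. In the worst case it takes $\Theta(n^2/\log n)$ row additions, or CNOT gates \cite{AHM07, PMH08}, and $\Theta(n/\log n)$ parallel steps \cite{J20}. Bounds of the same order hold for Clifford circuits, and hence for encoders of stabilizer codes \cite{CG97, AG04, J20}.

For sparse matrices and LDPC codes, it has not been clear whether one can do better. Gaussian elimination creates quadratic fill-in on almost all sparse patterns \cite{LRT79}, and the encoder of Richardson and Urbanke \cite{RU01} is quadratic in general. Linear-time encoding of all classical LDPC codes has been claimed \cite{LM10, SK14}, but Dikstein, Dinur and Sivan \cite{DDS23} show that the algorithm of \cite{LM10} fails, and ask about faster encoders. Efficient encoders are known for specially designed classical \cite{S96} and quantum \cite{W26, DO26} codes.

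The closest earlier work is that of Eberly \emph{et al.} \cite{E07}, who factor the inverse of a preconditioned sparse matrix into two block Krylov matrices and an inverse block Hankel matrix. Their factorization implies that, after preprocessing, a sparse system can be solved in $n^{3/2}(\log n)^{O(1)}$ operations. Thus the exponent $3/2$ is not new when workspace is available. However, their method works over a large field and stores several vectors of length $n$. It does not give a sequence of row operations, or a quantum encoder without ancillas.

In this paper, we will show that no workspace is needed: every sparse invertible binary matrix can be row reduced in $O(n^{3/2})$ operations and $\sqrt{n}\,(\log n)^{O(1)}$ parallel steps (Theorem 9). The proof writes the matrix in terms of a randomized Gauss--Seidel sweep $Z$ that runs in place. We then regard the data register itself as the state of a linear system with transition matrix $Z$. Because this system is observable and controllable in few steps, we can exchange parts of its state with wires that hold other data, and operate on them there. As a consequence, all classical and quantum LDPC codes have subquadratic encoders without workspace (Theorems 10 and 11).

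\section{Notation and terminology}

Matrices are over $\F = \F_2$ unless stated otherwise, and logarithms are binary. The notation $\Ot$ hides a fixed power of $\log n$. A matrix is \emph{$d$-sparse} if it has at most $d$ ones in each row and column.

A \emph{circuit} acts on wires, each holding one bit, by CNOT gates. Each gate adds a \emph{control} wire to a \emph{target} wire, and any two wires may interact. The \emph{size} is the number of gates, and the \emph{depth} is the number of layers of gates on disjoint wires. We reserve the term \emph{XOR circuit} for an ordinary acyclic circuit of two-input XOR gates.

A circuit \emph{implements} an invertible matrix $A$ if it replaces a register $x$ by $Ax$. It is an \emph{adder} for a matrix $\Phi$ if it replaces $(x,y)$ by $(x, y + \Phi x)$; we then write $y \add \Phi x$. In either case it may \emph{borrow} other wires, whose initial contents are arbitrary and must be restored.

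A permutation of $n$ wires is a product of two involutions, so it can be implemented in size $O(n)$ and depth 6. A \emph{fan-out}, which adds one wire to $k$ others, takes size $O(k)$ and depth $O(\log 2k)$: conjugate one CNOT by a binary tree of CNOTs on the targets. Hence a matrix with at most $w$ ones per row has an adder of depth $\Ot(w)$, with size proportional to its number of ones. None of these circuits borrows any wires.

We take $n$ to be large, and put
\[
s = \lceil \sqrt{n} \log n \rceil, \qquad m = \lceil n/s \rceil, \qquad t = 2s + 6 .
\]
Then $n \le sm \le 2n$ and $m = O(\sqrt{n}/\log n)$.

We also fix a small constant $\gamma > 0$. A circuit will be called \emph{thin} if it borrows at most $c\gamma n$ wires, where $c$ is an absolute constant. Bounds on size and depth may depend on $\gamma$ and $d$. A thin circuit is \emph{fast} if it has size $O(n \log n)$ and depth $\Ot(1)$. It is \emph{cheap} if it has size $O(n^{3/2})$ and depth $\Ot(\sqrt{n})$. A sequence of $O(m)$ fast circuits is cheap, and so is a sequence of $O(1)$ cheap circuits.

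The \emph{multiplicity} $\nu(Z)$ of a square matrix $Z$ is the largest nullity of $Z + \lambda I$, for $\lambda$ in the algebraic closure of $\F$. It equals the number of nontrivial invariant factors of $Z$. Therefore $\nu(Z^T) = \nu(Z)$, and for every nonzero polynomial $f$,
\begin{equation}\label{ker}
\dim \ker f(Z) \le \nu(Z) \deg f .
\end{equation}

\subsection{Duality}

Running a circuit backwards inverts its matrix. Exchanging control and target in every gate replaces the matrix by its inverse transpose. This gives the following standard principle.

\head{Adder duality} An adder for $\Phi$ yields an adder for $\Phi^T$ with the same size, depth and number of borrowed wires.
\vspace{1ex}

A pair $(C,Z)$ is \emph{observable in $m$ steps} if the rows of $C, CZ, \ldots, CZ^{m-1}$ span $\F^n$. A pair $(Z,B)$ is \emph{controllable in $m$ steps} if $(B^T, Z^T)$ is observable in $m$ steps; see \cite{K80}.

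\subsection{Good codes and multiplication formulas}

We will use two published theorems.

\head{Linear-size good codes \cite{S96}} There are constants $c_0, \delta_0 > 0$ such that for every $k$ some binary linear code of dimension $k$ has length at most $c_0 k$, distance at least $\delta_0 k$, and an encoding XOR circuit with at most $c_0 k$ gates and depth $O(\log 2k)$.

\head{Linear bilinear complexity \cite{CC88, STV92}} Multiplication in $\F_{2^k}$ has bilinear rank $O(k)$ over $\F$.
\vspace{1ex}

Taking $k = 2m-1$, we obtain $\kappa = O(m)$, linear forms $\alpha_i, \beta_i$, and polynomials $\pi_i$ of degree less than $2m-1$, such that
\begin{equation}\label{mult}
p\,u = \sum_{i=1}^{\kappa} \alpha_i(p)\, \beta_i(u)\, \pi_i
\end{equation}
for all polynomials $p,u \in \F[z]$ of degree less than $m$.

\section{Adding and exchanging}

We first collect some familiar devices. The second is Lupanov's table method \cite{L56}, and the third is the commutator construction of Ben-Or and Cleve \cite{BC92}.

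\head{Theorem 1} The following adders exist.
\begin{enumerate}
\item A map computed by an XOR circuit with $g$ gates, $k$ outputs and depth $\Delta$ has an adder of size $O(g+k)$ and depth $\Ot(\Delta+1)$ that borrows $g$ wires.
\item Any $k' \times k$ matrix has an adder of size
\[ O\big((k' + n^{1/4})(1 + k/\log n)\big) \]
and depth $\Ot(k)$ that borrows $O(n^{1/4})$ wires.
\item If $\Phi$ has $p$ rows, then an adder for $\Psi\Phi$ is obtained from two uses of adders for each of $\Psi$ and $\Phi$, with $p$ more borrowed wires.
\end{enumerate}

\pf (1) Borrow one wire per gate. Level by level, add to each such wire its two predecessors; each level consists of two sets of disjoint fan-outs. Add the outputs to $y$, and undo the levels. This adds to $y$ the desired value, plus a linear function of the initial borrowed contents. To cancel the latter, repeat with all gates controlled by $x$ omitted.

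(2) Cut the columns into strips of width $\lceil \frac14 \log n \rceil$. For each strip, an XOR circuit with $O(n^{1/4})$ gates and depth $O(\log n)$ computes all sums of its inputs. Apply (1) to the strips in turn.

(3) With a borrowed register $v$, perform $y \add \Psi v$ and then $v \add \Phi x$, and repeat both steps. \done

Adders also allow us to act on a subspace that is not spanned by coordinates.

\head{Theorem 2} Let $U$ be $n \times p$ and $V$ be $p \times n$, with $VU = I$, and let $T$ be an invertible $p \times p$ matrix. Then $I + U(T+I)V$ can be implemented with one circuit for $T$, six uses of adders for $U$ and $V$, and $p$ more borrowed wires.

\pf Write $x = x_0 + Uu$ with $Vx_0 = 0$, and borrow a register $v$. The sequence
\[ x \add Uv, \qquad v \add Vx, \qquad x \add Uv \]
takes $(x_0 + Uu,\, v)$ to $(x_0 + Uv,\, u)$. Apply $T$ to the borrowed register, and repeat the sequence. The result is $(x_0 + UTu,\, v)$. \done

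\subsection{Random rows}

We will need random matrices that have fast adders. We use the construction of small-bias distributions from good codes \cite{NN93}.

\head{Theorem 3} For $2^{-\sqrt{n}} \le \epsilon \le 1/2$ there is a distribution $\mathcal{D}_\epsilon$ on $\F^n$ such that:
\begin{enumerate}
\item every affine subspace of codimension $e$ has probability at most $2^{-e} + \epsilon$;
\item if $k \log (1/\epsilon) = O(n \log n)$, then every submatrix of a matrix with $k$ rows drawn from $\mathcal{D}_\epsilon$ has a fast adder.
\end{enumerate}

\pf Divide the $n$ coordinates into $\lceil 1/\gamma \rceil$ nearly equal blocks, and encode each with a linear-size good code. The resulting map $\Enc$ has relative distance at least some $\delta = \delta(\gamma) > 0$. Take $w = O(\log(1/\epsilon))$ with $(1-\delta)^w \le \epsilon$. Choose $w$ positions of $\Enc(x)$ independently and uniformly, keep each with probability $1/2$, and let $r \cdot x$ be the sum of those kept. This defines a random row $r$.

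For $x \ne 0$, the mean of $(-1)^{r \cdot x}$ is the $w$th power of the fraction of zeros in $\Enc(x)$, so it lies in $[0,\epsilon]$. Expanding the indicator of an affine subspace in characters gives (1).

For (2), divide the rows into $O(\log n)$ batches of at most $\gamma n/w$ rows. The contribution of one block of coordinates to one batch is computed by an XOR circuit with $O(\gamma n)$ gates and depth $O(\log n)$. Apply Theorem 1(1) to each such pair in turn. For a submatrix, omit outputs and set inputs to zero. \done

\subsection{Polynomial matrices}

A matrix with $O(n)$ rows and columns will be called \emph{light} if each of its submatrices has a cheap adder. A product of two light matrices is light. Indeed, each of its submatrices is a sum of $O(1)$ products of submatrices with inner dimension at most $\gamma n$, so Theorem 1(3) applies. We will use this fact only for products of at most six factors, so the constant $c$ remains absolute.

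\head{Theorem 4} Let $P(z)$ be a polynomial matrix of degree less than $m$, with at most $3t$ rows and columns. Then the matrix of the map $u(z) \mapsto P(z)u(z)$, on vectors of degree less than $m$, is light.

\pf By (\ref{mult}), $Pu = \sum_i \pi_i\, \alpha_i(P) \beta_i(u)$, where the forms are applied entrywise. Thus the map is a product of three maps. The first applies all the $\beta_i$ to each entry of $u$. The second multiplies by the $\kappa$ binary matrices $\alpha_i(P)$. The third combines the results with the $\pi_i$, entry by entry.

Each of the three is a direct sum of $O(n/k)$ blocks with sides at most $k$, where $k = \Theta(m)$ or $k = \Theta(t)$. So are its submatrices. Apply Theorem 1(2) to all blocks in parallel. The size is $O(nk/\log n) = O(n^{3/2})$, the depth is $\Ot(k)$, and $O(n^{5/4}/k) = o(n)$ wires are borrowed. Hence all three maps are light. \done

\section{Observable and controllable systems}

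We now show that a matrix of small multiplicity can be observed and controlled in $m$ steps through fast adders. Such input and output matrices play the role of the block projections of \cite{E07}, but they exist over $\F_2$.

\head{Theorem 5} Let $Z$ be $n \times n$ with $\nu(Z) \le s$. There are a $t \times n$ matrix $C$ and an $n \times t$ matrix $B$, all of whose submatrices have fast adders, such that $(C,Z)$ is observable and $(Z,B)$ is controllable in $m$ steps.

\pf Draw the rows of $C$ independently from $\mathcal{D}_\epsilon$, with $\epsilon = 2^{-m}/3$. Since $tm = O(n)$, Theorem 3 provides the adders.

For $x \ne 0$, let $e(x)$ be the dimension of the span of $x, Zx, \ldots, Z^{m-1}x$. If $e(x) = e < m$, then $x$ is annihilated by one of the $2^e$ monic polynomials of degree $e$ in $Z$. By (\ref{ker}), there are at most $2^{e(s+1)}$ such $x$. The same bound holds for $e = m$, since $n \le sm$.

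One row of $C$ annihilates a given $e$-dimensional space, $1 \le e \le m$, with probability at most $2^{-e} + \epsilon \le 2^{-e/2}$. Thus observability fails with probability at most
\[ \sum_{e \ge 1} 2^{e(s+1)}\, 2^{-et/2} = \sum_{e \ge 1} 4^{-e} = \tfrac13 . \]
To obtain $B$, apply this argument to $Z^T$ and use adder duality. \done

The next theorem is the main step. It passes from a circuit for $Z$ to a circuit for $I+Z$, without ever making a copy of the state. Its proof uses the usual chain bases of system theory \cite{K80} and the displacement rank method of \cite{KKM79}.

\head{Theorem 6} Suppose that the $n \times n$ matrix $Z$ is implemented by a fast circuit, that $\nu(Z) \le s$, and that $I + Z$ is invertible. Then $I+Z$ is implemented by a cheap circuit.

\pf Take $B$ and $C$ from Theorem 5. We write $X \equiv_k X'$ if $\rank(X + X') \le k$.

\emph{Chain bases.} Let $b_j$ be the columns of $B$. Scan the vectors $Z^i b_j$, $i < m$, in lexicographic order of $(i,j)$, and keep each one that is independent of its predecessors. If $Z^i b_j$ is discarded, then so is $Z^{i+1} b_j$, as we see by multiplying its dependence by $Z$. The kept indices therefore form at most $t$ \emph{chains} $(j,0), (j,1), \ldots$, each of length at most $m$.

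The kept vectors are the columns of an invertible matrix $K$. Let $S$ be the shift that takes the unit vector $(j,i)$ to $(j,i+1)$, and to zero at the end of a chain. Dually, the rows of the matrices $CZ^i$ yield an invertible matrix $W$, with its own chains and shift $R$. The pairs of matrices below agree except at the ends of chains:
\begin{equation}\label{shift}
ZK \equiv_t KS, \qquad WZ \equiv_t R^T W, \qquad R^T R \equiv_t I .
\end{equation}

\emph{Adders for $K$ and $W$.} Let $W'$ consist of some rows of $W$. To perform $y \add W'x$, for $i = 0, \ldots, m-1$ add the required rows of $Cx$ to the wires of $y$ with index $i$, and then apply $Z$ to $x$. Finally apply $Z^{-m}$ to $x$.

Let $K'$ consist of some columns of $K$, so that $K'v = \sum_i Z^i B v_i$ for suitable pieces $v_i$ of $v$. To perform $x \add K'v$, first apply $Z^{-m}$ to $x$. Then, for $i = m-1, \ldots, 0$, apply $Z$ to $x$ and perform $x \add B v_i$. Both adders consist of $O(m)$ fast circuits, so they are cheap.

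\emph{Adders for $K^{-1}$.} Put $M = K^{-1}W^{-1}$. By (\ref{shift}),
\[ SM \equiv_t K^{-1} Z W^{-1} \equiv_t M R^T , \]
and hence $SMR \equiv_{3t} M$. Write $M = GH + SMR$, where $G$ has $3t$ columns. Since $S^m = 0$, iteration gives
\[ M = \sum_{i<m} S^i G H R^i = M_1 M_2 , \]
where $M_2 y = (HR^i y)_{i<m}$ and $M_1 (v_i)_{i<m} = \sum_i S^i G v_i$.

The entry of $M_1$ in row $(j,l)$ and column $(k,i)$ is $G_{(j,l-i),k}$. The entry of $M_2$ in row $(k,i)$ and column $(j,l)$ is $H_{k,(j,l+i)}$. Here entries with indices outside a chain are zero. Thus both are submatrices of the polynomial multiplication matrices of Theorem 4. For $M_2$, identify column $l$ with the power $z^{m-1-l}$ and row $i$ with $z^{m-1+i}$. It follows that $M$ is light.

Now $K^{-1} = MW$. Divide the inner index into $O(1)$ pieces of size at most $\gamma n$, and use Theorem 1(3). We find that any set of rows of $K^{-1}$ has a cheap adder.

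\emph{The main factor.} Let $N = K(I+S)K^{-1}$. Divide the chains of $K$ into $O(1)$ groups, each with at most $\gamma n$ indices. For one group, let $U$ be the corresponding columns of $K$, let $V$ be the corresponding rows of $K^{-1}$, and let $T$ be the corresponding block of $I+S$. Then $VU = I$, and $T$ is implemented by a ladder of CNOTs along each chain, in size $O(n)$ and depth at most $m$. By Theorem 2, $I + U(T+I)V$ has a cheap circuit. The product of these matrices over all groups is $N$.

\emph{The remaining factor.} By (\ref{shift}), the invertible matrix $X = (I+Z)N^{-1}$ satisfies $X \equiv_t I$. Let $\mathcal{J}$ be the image of $X+I$. Within $\ker(X+I)$, choose a complement $\mathcal{Q}$ of $\mathcal{J} \cap \ker(X+I)$. Then $\mathcal{Q}$ has codimension $p \le 2t$ in $\F^n$, and it has a complement $\mathcal{P}$ containing $\mathcal{J}$.

The matrix $X$ preserves $\mathcal{P}$ and is the identity on $\mathcal{Q}$. Therefore $X = I + U(T+I)V$, where the columns of $U$ are a basis of $\mathcal{P}$, $V$ gives the coordinates of the projection along $\mathcal{Q}$, and $T = VXU$. By Theorem 1(2) and adder duality, $U$ and $V$ have adders of size $O(nt/\log n) = O(n^{3/2})$ and depth $\Ot(t)$. Gaussian elimination implements $T$ by a permutation and $O(p)$ fan-outs, in size $O(t^2)$ and depth $\Ot(t)$. By Theorem 2, $X$ has a cheap circuit, and hence so does $I + Z = XN$. \done

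\section{Splitting and multiplicity}

To apply Theorem 6, we write a sparse matrix as a sum of two triangular matrices, as in the Gauss--Seidel method.

\head{Example 1} Let $A = A_- + A_+$ be the $4 \times 4$ matrix with ones everywhere off the diagonal, split into its lower and upper parts. Adding to each of four wires, in turn, the other three implements $Z = (I+A_-)^{-1}(I+A_+)$, and $A = (I+A_-)(I+Z)$. For the direct sum of $n/4$ copies of $A$, however, this procedure gives a matrix of multiplicity at least $n/4$. \done

We will reduce the multiplicity by adding the same random block-diagonal matrix to both parts. This leaves their sum unchanged.

In this section we put
\[ a = \lceil 3 \log n \rceil, \qquad f = \lceil \sqrt{n}\, \rceil . \]
A \emph{random block} is an $h \times h$ matrix, $h \le n$, whose rows are drawn independently from $\mathcal{D}_\epsilon$ with $\epsilon = n^{-3}$ and restricted to their first $h$ coordinates. Its adder is fast.

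Let $\K$ be any extension field of $\F$. Binary vectors that are independent over $\F$ remain so over $\K$. Hence, by Theorem 3, a row of a random block lies in a given affine subspace of $\K^h$ of codimension at least $a$ with probability at most $2n^{-3} \le n^{-2}$.

\head{Theorem 7} Let $Y$ be a random block, and let
\[ \Gamma = \begin{bmatrix} \Gamma_{11} & \Gamma_{12} + Y \\ \Gamma_{21} & \Gamma_{22} \end{bmatrix}, \]
where the $\Gamma_{ij}$ are fixed matrices over $\K$. Suppose that the bottom block row and the left block column both have rank at least $\rho$; they may be empty if $\rho = 0$. Then $\rank \Gamma \ge \rho + h - a - f$, except with probability at most $n^{-f}$.

\pf Begin with the span $\Sigma$ of the bottom rows, and adjoin the $h$ top rows one at a time. Take first those top rows whose left parts extend a basis of the row space of $\Gamma_{21}$ to a basis of the row space of the left block column. Each of them increases $\dim \Sigma$, whatever $Y$ is.

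From then on, the projection of $\Sigma$ on the left coordinates has dimension at least $\rho$. So the vectors in $\Sigma$ that vanish on those coordinates form a space of dimension at most $\dim \Sigma - \rho$. As long as $\dim \Sigma < \rho + h - a$, the next row of $\Gamma$ therefore lies in $\Sigma$ only if the next row of $Y$ lies in an affine subspace of codimension at least $a$. Call this event a failure; its conditional probability is at most $n^{-2}$.

The probability of $f$ or more failures is at most $\binom{h}{f} n^{-2f} \le n^{-f}$. With fewer failures, the final dimension is at least $\min(\rho + h - a,\ \rho + h - f)$. \done

\head{Theorem 8} Let $A$ be an invertible $d$-sparse $n \times n$ matrix, where $4d$ divides $n$. After a permutation of its rows, $A = E(I+Z)$, where $E$ and $Z$ are implemented by fast circuits and $\nu(Z) \le s$.

\pf \emph{The splitting.} Put $b = 2d$ and $h = n/(2b)$, and divide the indices into $b$ blocks of size $2h$. Allow a row to occupy a position in block $j$ if it has no ones in the columns of block $j$. Each row is excluded from at most $2hd = n/2$ positions, and each position excludes at most $n/2$ rows. By Hall's theorem we may permute the rows so that all diagonal blocks vanish. Then $A = A_- + A_+$, with strictly lower and upper block triangular parts.

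Let $D$ be block diagonal, with independent blocks of the form
\[
D_j = \begin{bmatrix} I & 0 \\ Y_1 & I \end{bmatrix}
\begin{bmatrix} I & Y_2 \\ 0 & I \end{bmatrix}
\begin{bmatrix} I & 0 \\ Y_3 & I \end{bmatrix},
\]
where $Y_1, Y_2, Y_3$ are independent random blocks. Each $D_j$ is implemented by three fast adders. Put
\[ E = D + A_-, \qquad E' = D + A_+, \qquad Z = E^{-1}E' . \]
Then $A = E + E' = E(I+Z)$. To implement $E$, for $j = b, \ldots, 1$ apply $D_j$ to the $j$th block of $x$, and then add to it the $j$th block of $A_- x$. The matrix $E'$ is implemented similarly, in the opposite order. Thus $E$ and $Z$ have fast circuits.

\emph{One block.} We claim that for every fixed $2h \times 2h$ matrix $X$ over $\K$, the nullity of $D_j + X$ is at most $2(a+f)$, except with probability at most $3n^{-f}$.

Let $\Lambda_1$ and $\Lambda_3$ be the outer factors of $D_j$; each is its own inverse. The matrix $\Lambda_1 (D_j + X) \Lambda_3$ is obtained from $\Gamma_0 = I + \Lambda_1 X \Lambda_3$ by adding $Y_2$ to the top right block. Moreover,
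\begin{align*}
\begin{bmatrix} 0 & I \end{bmatrix} \Gamma_0 \Lambda_3
&= \begin{bmatrix} Y_3 & I \end{bmatrix} + \begin{bmatrix} Y_1 & I \end{bmatrix} X, \\
\Lambda_1 \Gamma_0 \begin{bmatrix} I \\ 0 \end{bmatrix}
&= \begin{bmatrix} I \\ Y_1 \end{bmatrix} + X \begin{bmatrix} I \\ Y_3 \end{bmatrix}.
\end{align*}
The left half of the first matrix is $Y_3$ plus a matrix independent of $Y_3$. The bottom half of the second is $Y_1$ plus a matrix independent of $Y_1$. Apply Theorem 7 with $\rho = 0$ to each. Except with probability $2n^{-f}$, the bottom block row and the left block column of $\Gamma_0$ both have rank at least $h - a - f$. A third application, to $Y_2$ with $\rho = h-a-f$, proves the claim.

\emph{All blocks.} Now let $X$ be a fixed $n \times n$ matrix over $\K$, and let $\Gamma^{(j)}$ consist of the first $j$ block rows and columns of $D + X$. Choose a maximal nonsingular submatrix of $\Gamma^{(j-1)}$, and adjoin the $j$th block of rows and columns. The Schur complement has the form $D_j + X_j$, where $X_j$ is independent of $D_j$. Therefore
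\[ \rank \Gamma^{(j)} \ge \rank \Gamma^{(j-1)} + \rank (D_j + X_j) . \]
By the claim, the nullity of $D+X$ is at most $2b(a+f) \le s$, except with probability at most $3bn^{-f}$.

\emph{All eigenvalues.} The matrix $Z + I$ is invertible, since $A$ is. For $\lambda \ne 1$,
\[ E(Z + \lambda I) = (1+\lambda)\Big( D + \frac{A_+ + \lambda A_-}{1+\lambda} \Big), \]
so the preceding bound applies to the nullity of $Z + \lambda I$. If this nullity exceeds $s$ and $\lambda$ has degree $e$ over $\F$, then the $e$ conjugates of $\lambda$ give the same nullity, and so $e \le n/s \le f$. There are at most $2^{f+1}$ such $\lambda$. Hence $\nu(Z) > s$ with probability at most $6b(2/n)^f$, which tends to zero. \done

\section{Row reduction and encoding}

Theorems 6 and 8 still borrow a small fraction of $n$ wires. We obtain these wires from the data register itself, by one round of sparse elimination.

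\head{Theorem 9 (sparse row reduction)} For each fixed $d$, every invertible $d$-sparse $n \times n$ matrix $A$ is implemented by a circuit on exactly $n$ wires with size $O(n^{3/2})$ and depth $\Ot(\sqrt{n})$. In particular, $A$ can be reduced to $I$ by $O(n^{3/2})$ row additions.

\pf We may assume that $n$ is large. Since $A$ is invertible, we may permute its rows so that its diagonal entries are ones. Choose greedily a set of indices on which the principal submatrix is the identity. Each choice excludes fewer than $2d$ indices, so at least $n/(2d)$ can be chosen. Keep $k$ of them, where $n/(4d) \le k \le n/(2d)$ and $8d^2$ divides $n' = n - k$. After reordering the indices,
\[
A = \begin{bmatrix} I & A_{12} \\ A_{21} & A_{22} \end{bmatrix}
= \begin{bmatrix} I & 0 \\ A_{21} & I \end{bmatrix}
\begin{bmatrix} I & 0 \\ 0 & A' \end{bmatrix}
\begin{bmatrix} I & A_{12} \\ 0 & I \end{bmatrix},
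\]
where $A' = A_{22} + A_{21}A_{12}$ is invertible and $2d^2$-sparse. The permutations and the two outer factors take size $O(n)$ and depth $\Ot(1)$, and borrow nothing.

Apply Theorems 8 and 6 to $A'$, with $n'$ in place of $n$. They give a circuit of the required size and depth that borrows at most $c\gamma n'$ wires. Choose $\gamma \le 1/(4cd)$. The $k$ wires on which the middle factor is the identity may then serve as the borrowed wires. \done

The random choices in Theorems 5 and 8 succeed with probability at least a constant, and success can be checked by linear algebra. Thus the circuit can be found in expected polynomial time, given the good codes and the formula (\ref{mult}), which do not depend on $A$.

\subsection{Classical LDPC codes}

\head{Theorem 10} A binary code of length $n$ with a $d$-sparse parity-check matrix has a systematic encoding circuit on $n$ wires with size $O(n^{3/2})$ and depth $\Ot(\sqrt{n})$.

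\pf Delete redundant checks, and order the coordinates so that the check matrix is $[H_1 \ H_2]$ with $H_1$ invertible. Starting from $(0,u)$, add $H_2 u$ to the first register, and then run the circuit for $H_1$ backwards. The result is the codeword $(H_1^{-1}H_2 u,\, u)$. \done

\subsection{Quantum LDPC codes}

A stabilizer code is \emph{$d$-sparse} if it has Pauli generators of weight at most $d$ such that each qubit is in the support of at most $d$ of them. It need not be a CSS code. An \emph{encoder} for an $[[n,k]]$ code is a unitary that maps the states $\ket{0^{n-k}}\ket{\psi}$ onto the code space.

The standard encoder \cite{CG97} first row reduces the generators, which destroys their sparsity. We keep the given generators, and change basis only at the end.

\head{Theorem 11} Every $d$-sparse $[[n,k]]$ stabilizer code has an encoder on $n$ qubits that consists of $O(n^{3/2})$ one- and two-qubit Clifford gates and has depth $\Ot(\sqrt{n})$.

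\pf Keep $r = n-k$ independent generators. Choose a set $P_1$ of qubits that is an information set for the span of their $X$-parts. A stabilizer with zero $X$-part commutes with every generator, so its $Z$-part, if nonzero, cannot be supported in $P_1$. Hence the $Z$-parts of such stabilizers have an information set $P_2$ disjoint from $P_1$.

Conjugate by Hadamard gates on $P_2$; these gates are undone at the end of the circuit. The $X$-parts of the generators, restricted to the $r$ qubits of $P = P_1 \cup P_2$, are now independent. They form the columns $a_1, \ldots, a_r$ of an invertible $d$-sparse matrix $A$.

Color the generators with at most $d^2$ colors, so that generators of equal color have disjoint supports, and number them color by color. Write
\[ g_i = X^{a_i} Z^{c_i} \otimes Q_i , \]
where the first factor acts on $P$, and $Q_i$ is a Pauli operator, including a phase, on the other $k$ qubits. For $u \in \F^r$ we have
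\[
g_r^{u_r} \cdots g_1^{u_1} \ket{0}\ket{\psi}
= (-1)^{q(u)} \ket{Au} \otimes Q_r^{u_r} \cdots Q_1^{u_1} \ket{\psi},
\]
where $q(u) = \sum_{i<j} (a_i \cdot c_j)\, u_i u_j$.

Apply Hadamard gates to $P$, which puts it in the uniform superposition of all $\ket{u}$. For $i = 1, \ldots, r$, apply $Q_i$ controlled by $u_i$. Then apply a controlled-$Z$ gate for each monomial of $q$. By sparsity and the coloring, these steps take $O(n)$ gates and constant depth. Finally, apply the circuit of Theorem 9 for $A$ to $P$. The output is
\[ 2^{-r/2} \sum_u g_r^{u_r} \cdots g_1^{u_1} \ket{0}\ket{\psi} , \]
which is fixed by every generator. The circuit is unitary and the code space has dimension $2^k$, so this is an encoder. \done

For $k = 0$, Theorem 11 says that every stabilizer state with sparse generators can be prepared with $O(n^{3/2})$ gates and no ancillas or measurements. By contrast, almost all stabilizer states require $\Omega(n^2/\log n)$ gates, by counting.

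\subsection{Smaller circuits}

We have not shown that the exponent $3/2$ is optimal. It comes from balancing about $m$ sweeps against dense operations on $n/m$ inputs and outputs. Since there are only $2^{O(n \log n)}$ sparse matrices, counting gives no superlinear lower bound. Whether every LDPC code has an encoder of nearly linear size, even with unlimited workspace, remains open.

\end{document}
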